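\documentclass[12pt]{article}
\usepackage[a4paper,top=2cm,bottom=2cm,left=1in,right=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\ov}{\overline}

\title{Good access to the crack for Griffith almost-minimizers in any dimension, and up to the boundary in the plane}
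\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in any dimension $N\geq 2$, the crack of a Griffith almost-minimizer is locally the interface between two John domains, except on a closed set of dimension less than $N-1$. Away from this set the displacement is locally in $L^\infty\cap SBV^2$, and across it the same is true after subtracting a piecewise rigid motion. Partial regularity of the crack in any dimension follows for the energy density $|e(u)|^2$. In the plane, we show that five John domains suffice at every point, so that there are at most five traces, and that minimizers of the Dirichlet problem are in $L^\infty\cap SBV^2$ up to the boundary.
\end{abstract}

\tableofcontents

\section{Introduction}

In the variational theory of brittle fracture, a linearly elastic body occupying an open set $\Omega\subset\R^N$ is described by a crack $K\subset\Omega$ and a displacement $u\colon\Omega\setminus K\to\R^N$. Its Griffith energy is
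\[
\G(u,K)=\int_{\Omega\setminus K}\A e(u):e(u)\,dx+\HH^{N-1}(K),
\]
where $e(u)=(\nabla u+\nabla u^T)/2$ and $\A$ is the elasticity tensor. This energy controls neither $u$ nor $\nabla u$. Minimizers are therefore constructed in the large space $GSBD$ \cite{DM,CC21}, and their jump set is then shown to be essentially closed \cite{CFI,CCI,CC19,FLS1}.

Most of the finer theory is two-dimensional. In the plane, the crack is a $C^1$ curve outside a set of dimension less than one \cite{BIL,FLS2,FLS3}, and global minimizers with a connected crack have been classified for isotropic materials \cite{LLN}. In any dimension, one knows that almost-minimality passes to Hausdorff limits \cite{LL2}, that the crack is uniformly rectifiable \cite{Lab}, and that it is smooth wherever it is flat and separates the two sides of a ball \cite{LL1}. Whether this separation holds almost everywhere is posed as a problem in \cite{LL1}, and partial regularity for $N\geq3$ is still listed as open in \cite{LLN}.

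Our starting point is the work of Labourie, Lamberti and Lemenant \cite{LLL}. For $N=2$ and at interior points, they cover the complement of the crack by a bounded, but not explicit, number of John domains on which $u$ has a H\"older-type bound. They deduce that $u$ is locally in $L^\infty\cap SBV^2$ and has finitely many traces. We go further in three directions: the dimension, the number of domains, and the boundary. The definitions are recalled in Section~\ref{s:prelim}.

\begin{theorem}\label{T1}
Let $N\geq2$. There exists $\eta\in(0,1)$, depending only on $N$ and $\A$, with the following property. For every topological almost-minimizer $(u,K)$ in $\Omega\subset\R^N$ there is a relatively closed set $\Sigma\subset K$ with
\[
\dim_{\HH}\Sigma\leq N-1-\eta
\]
such that, for all $x_0\in K\setminus\Sigma$ and all small $r>0$, one can find two disjoint John domains $U^\pm$, with a universal John constant, satisfying
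\[
B(x_0,r)\setminus K\subset U^+\cup U^-\subset B(x_0,40r)\setminus K .
\]
The oscillation of $u$ on each of them is at most $Mr^{1/2}$, where $M$ does not depend on $r$. In particular $u$ has at most two traces at $x_0$, and $u\in L^\infty(V)\cap H^1(V\setminus K)\subset SBV^2(V)$ for every open set $V\Subset\Omega\setminus\Sigma$.
\end{theorem}

Here a \emph{trace} at $x_0$ is a limit of $u(y_k)$ along a sequence $y_k\to x_0$ in $\Omega\setminus K$. The proof shows that $K$ separates all small balls centered on $K\setminus\Sigma$. This solves the problem raised in \cite{LL1}, and the main theorem of that paper then gives partial regularity.

\begin{corollary}\label{Creg}
Let $N\geq2$ and $\A e(u):e(u)=|e(u)|^2$. If $(u,K)$ is an almost-minimizer with gauge $h(r)=h(1)r^\alpha$, $\alpha\in(0,1)$, for instance a minimizer, then $K\setminus\Sigma$ is a $C^{1,\gamma}$ hypersurface for some $\gamma>0$.
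\end{corollary}

The next statement holds at all locations, including the points of $\Sigma$. Its second half is a counterpart, for almost-minimizers in any dimension and with the exponent $2$, of Friedrich's planar piecewise Korn inequality \cite{Fr}.

\begin{theorem}\label{T2}
Let $N\geq 2$. There exist $\tau>0$, $C\geq1$ and $q>2$, depending only on $N$ and $\A$, such that the following holds. Let $(u,K)$ be a topological almost-minimizer with gauge $h$ in $\Omega\subset\R^N$, and let $x_0\in K$, $B(x_0,8r)\subset\Omega$, $h(8r)\leq\tau$. Then $B(x_0,r)\setminus K$ is covered by countably many John domains $U_i\subset B(x_0,2r)\setminus K$, with a universal John constant and bounded overlap, such that
\begin{equation}\label{count}
\card\{i:\diam U_i\geq t\}\leq C(r/t)^{N-1-\eta}\qquad\text{for }0<t\leq r .
\end{equation}
Moreover there is a piecewise rigid motion $a$ such that $v=u-a$ belongs to $SBV^2(B(x_0,r))$ and
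\[
|v|\leq Cr^{1/2},\qquad \int_{B(x_0,r)}|\nabla v|^2\,dx+\HH^{N-1}(J_v)\leq Cr^{N-1}.
\]
If $h=0$, then $\nabla v\in L^q(B(x_0,r))$, and in particular $e(u)\in L^q_{\rm loc}(\Omega)$.
\end{theorem}

In the plane, the number of domains in \cite{LLL} can be replaced by five, whatever the tensor $\A$. The price is that the domains lie in $B(x_0,\kappa r)$ instead of $B(x_0,3r)$.

\begin{theorem}\label{T3}
Let $N=2$. There exist $\kappa\geq1$ and $\tau>0$, depending only on $\A$, such that the following holds. Let $(u,K)$ be a topological almost-minimizer with gauge $h$ in $\Omega$, and let $x_0\in K$, $B(x_0,\kappa r_0)\subset\Omega$, $h(\kappa r_0)\leq\tau$. For every $r\in(0,r_0]$, the set $B(x_0,r)\setminus K$ is covered by at most five John domains contained in $B(x_0,\kappa r)\setminus K$, with a John constant depending only on $\A$. The oscillation of $u$ on each of them is at most $Mr^{1/2}$, where $M$ does not depend on $r$.

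In particular $u$ has at most five traces at each point of $K$. If $h=0$, then $\nabla u\in L^q_{\rm loc}(\Omega)$, with $q>2$ as in Theorem~\ref{T2}.
\end{theorem}

Finally, for the Dirichlet problem the local integrability result of \cite{LLL} becomes global.

\begin{theorem}\label{T4}
Let $\Omega\subset\R^2$ be a bounded domain of class $C^1$ and let $g\in W^{1,\infty}(\R^2;\R^2)$. If $(u,K)$ is a Dirichlet minimizer with datum $g$, then $\ov\Omega\setminus K$ is covered by finitely many John domains contained in $\R^2\setminus K$, and
\[
u\in L^\infty(\Omega)\cap H^1(\Omega\setminus K)\subset SBV^2(\Omega).
\]
Moreover $u$ has finitely many traces at each point of $K$, including those on $\dd\Omega$.
\end{theorem}

Two natural statements are not reached. For $N\geq3$, we do not know whether finitely many John domains suffice near $\Sigma$, because we cannot exclude long thin components of $\Omega\setminus K$ running along this set. For $N=2$, the expected number of traces is three, as at a triple junction and as in the scalar case \cite{LL3}.

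Let us describe the main argument. For the Mumford--Shah functional, the holes of a flat crack are filled by means of the coarea formula \cite{Dav}, which has no analogue for $e(u)$. We never estimate these holes. We keep the smallness threshold on the elastic energy \emph{fixed} and let the normalized jump tend to infinity. The limit crack then separates exactly, and for such a minimizer we prove that the energy decays by a factor $1/2$. This leaves enough room to conclude that, before the limit, the energy stays below the threshold at the next scale. The crack is thus flat at all scales, and separation comes out at the end. The main external tool is the limit theorem of \cite{LL2}.

Section~\ref{s:sep} contains this argument. In Section~\ref{s:size} we estimate the size of $\Sigma$ and prove Theorems~\ref{T1} and~\ref{T2} and Corollary~\ref{Creg}. Section~\ref{s:plane} deals with escape paths and with the number of components in the plane, and Theorems~\ref{T3} and~\ref{T4} are proved in Section~\ref{s:end}.

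\section{Preliminaries and notation}\label{s:prelim}

\subsection{Competitors and almost-minimizers}

The tensor $\A$ is a symmetric linear map on $\R^{N\times N}$ which vanishes on skew-symmetric matrices and is positive definite on symmetric ones. We write
\[
W(u)=\A e(u):e(u),\qquad \G(u,K;E)=\int_{E\setminus K}W(u)\,dx+\HH^{N-1}(K\cap E).
\]
A \emph{rigid motion} is an affine map with skew-symmetric gradient. Balls are open and $B_r=B(0,r)$. Unless otherwise stated, constants depend only on $N$ and $\A$.

A \emph{pair} in $\Omega$ consists of a relatively closed set $K\subset\Omega$ and of $u\in H^1_{\rm loc}(\Omega\setminus K;\R^N)$. A \emph{competitor} of $(u,K)$ in a ball $B\Subset\Omega$ is a pair $(v,L)$ which coincides with $(u,K)$ outside $B$. It is \emph{topological} if any two points of $\Omega\setminus(K\cup B)$ lying in different components of $\Omega\setminus K$ also lie in different components of $\Omega\setminus L$.

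\begin{remark}\label{R:top}
A competitor is topological if $L\supset K$. More generally, let $O_1,\dots,O_m\Subset B$ be disjoint open sets, assume that $L\supset K\setminus\bigcup_iO_i$, and that each $\dd O_i\setminus L$ lies in a single component $V_i$ of $\Omega\setminus K$. Then the competitor is topological. Indeed, assign $V_i$ to the points of $O_i$, and to any other point its own component of $\Omega\setminus K$. This assignment is locally constant on $\Omega\setminus L$.
\end{remark}

A \emph{gauge} is a nondecreasing function $h\colon(0,\infty)\to[0,\infty]$ with $h(0^+)=0$. A \emph{topological almost-minimizer} with gauge $h$ is a pair of locally finite energy such that $K$ is the support of $\HH^{N-1}|_K$ in $\Omega$ and
\[
\G(u,K;B)\leq\G(v,L;B)+h(r)r^{N-1}
\]
for every ball $B\Subset\Omega$ of radius $r$ and every topological competitor in $B$. We omit the word ``topological'' if this holds for all competitors, and the word ``almost'' if $h=0$. A \emph{global minimizer} is a topological minimizer in $\R^N$. These notions are invariant under the rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$, $K\mapsto(K-x)/r$, $h\mapsto h(r\,\cdot)$.

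By \cite{FLS1} (see also \cite[Section 2]{LL2}), there is $\tau_0>0$ such that, if $B(x,r)\subset\Omega$ and $h(r)\leq\tau_0$,
\begin{equation}\label{AR}
\G(u,K;B(x,r))\leq Cr^{N-1},\qquad\text{and}\quad \HH^{N-1}(K\cap B(x,r))\geq C^{-1}r^{N-1}\ \text{ if }x\in K.
\end{equation}
All thresholds on $h$ below are taken smaller than $\tau_0$. For $x\in K$ and $B(x,r)\subset\Omega$ we use the scale-invariant quantities
\[
\omega(x,r)=r^{1-N}\int_{B(x,r)\setminus K}W(u),\qquad
\beta(x,r)=r^{-1}\min_{|\nu|=1}\ \sup_{y\in K\cap B(x,r)}|(y-x)\cdot\nu| .
\]

Let now $\Omega$ and $g$ be as in Theorem~\ref{T4}. Let $u$ minimize $\int_\Omega W(u)+\HH^1(J_u)$ among the fields which are in $GSBD^2$ near $\ov\Omega$ and equal to $g$ outside $\Omega$, and let $K\subset\ov\Omega$ be the support of $\HH^1|_{J_u}$. We call $(u,K)$ a \emph{Dirichlet minimizer}. Chambolle and Crismale \cite[Section 5]{CC19} proved that $\HH^1(K\setminus J_u)=0$ and that, for some $c>0$,
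\begin{equation}\label{ARb}
\HH^1(K\cap B(x,r))\geq cr\qquad\text{for all }x\in K,\ 0<r\leq c .
\end{equation}
Thus $(u,K)$ is a pair in $\R^2$, and it minimizes $\G(\cdot\,;\ov\Omega)$ among the pairs $(v,L)$ in $\R^2$ with $L\subset\ov\Omega$ and $v=g$ outside $\ov\Omega$.

\subsection{Limits and minimal sets}

A \emph{minimal set} is a relatively closed set $K$ of locally finite measure, equal to the support of $\HH^{N-1}|_K$, which minimizes $\HH^{N-1}$ among its topological competitors.

\begin{theorem}[{\cite[Theorem 2.7 and Section 3.1]{LL2}}]\label{T:lim}
Let $(u_j,K_j)$ be topological almost-minimizers with gauges $h_j$ in open sets $\Omega_j$. Assume that every compact subset of the open set $\Omega$ lies in $\Omega_j$ for large $j$, and that $h_j(r)\to0$ whenever $\Omega$ contains a closed ball of radius $r$. Then there are a subsequence and a topological minimizer $(u,K)$ in $\Omega$ such that:
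\begin{enumerate}[label=(\roman*)]
\item $K_j\to K$ in local Hausdorff distance in $\Omega$;
\item for each component $O$ of $\Omega\setminus K$ there are rigid motions $a_j$ with $u_j-a_j\to u$ in $L^2_{\rm loc}(O)$;
\item $W(u_j)\,dx\rightharpoonup W(u)\,dx$ and $\HH^{N-1}|_{K_j}\rightharpoonup\HH^{N-1}|_K$ as Radon measures in $\Omega$.
\end{enumerate}
If $e(u)=0$, then $K$ is a minimal set.
\end{theorem}

We will often use the following consequence of (i): a compact curve in $\Omega\setminus K$ stays at a definite distance from $K_j$ for large $j$.

Lipschitz deformations inside a ball produce topological competitors \cite[Section 2]{LL2}. Hence a minimal set is minimal in the sense of Almgren, so it is rectifiable \cite{Alm} and defines a stationary varifold of multiplicity one.

\begin{lemma}\label{L:allard}
There exist $c_0\in(0,1/2)$ and $\beta_0\in(0,c_0/200)$ such that the following holds. If $K$ is a minimal set in $B_1$, $0\in K$ and $\beta(0,1)\leq\beta_0$, then after a rotation $K$ coincides in $B_{c_0}$ with the graph of a smooth function $f$ satisfying $f(0)=0$, $|\nabla f|\leq10^{-3}$ and $|D^kf|\leq C(N,k)$ for all $k$.
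\end{lemma}

\begin{proof}
Suppose that $K\subset\{|x_N|\leq\beta_0\}$. For $s<1$ close to $1$, replace $K\cap B_s$ by the union of $B_s\cap\{x_N=0\}$ and $\dd B_s\cap\{|x_N|\leq\beta_0\}$. This competitor is topological by Remark~\ref{R:top}, applied to the two half-balls. So $\HH^{N-1}(K)$ exceeds the measure of the unit $(N-1)$-disk by at most $C\beta_0$. The conclusion follows from Allard's theorem \cite[Theorem 24.2]{Sim} and interior estimates for the minimal surface equation.
\end{proof}

By the bound on $D^2f$, we can fix $\theta_0\in(0,c_0/4)$ such that every $K$ as in the lemma satisfies $\beta(y,t)\leq\beta_0/4$ for $y\in K\cap\ov B_{\theta_0}$ and $t\leq2\theta_0$. Consequently, if $K_j\to K$ and $t\leq\theta_0$ is fixed, then for large $j$
\begin{equation}\label{limflat}
\beta_{K_j}(y,t)\leq\beta_0\qquad\text{for all }y\in K_j\cap\ov B_{\theta_0/2}.
\end{equation}

\subsection{John domains and Korn inequalities}

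A bounded open set $U$ is a \emph{John domain} with center $p$ and constant $\alpha\in(0,1]$ if each of its points is joined to $p$ by a $1$-Lipschitz curve $\gamma\colon[0,\ell]\to U$, ending at $p$, with $\dist(\gamma(t),U^c)\geq\alpha t$.

Let $(u,K)$ be a pair with $K\neq\emptyset$, and set
\[
d(z)=\dist(z,K),\qquad \Delta(z)=B(z,d(z)/4).
\]
An \emph{escape path} with constant $\alpha\in(0,1]$ is a $1$-Lipschitz curve $\gamma\colon[0,\ell]\to\Omega\setminus K$ such that $d(\gamma(t))\geq\alpha t$. Any final portion of an escape path is again an escape path. For a ball $B\subset\Omega\setminus K$, we denote by $a_B$ the $L^2(B)$-projection of $u$ on the rigid motions, and we put $a_z=a_{\Delta(z)}$.

The estimates of this subsection are the $N$-dimensional form of those in \cite[Section 4]{LLL}. They hold in any open set $U\subset\Omega\setminus K$ such that
\begin{equation}\label{morrey}
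\int_{B(x,r)}|e(u)|^2\leq C_*r^{N-1}\qquad\text{for all }B(x,r)\subset U,
\end{equation}
with constants depending on $N$, $C_*$ and $\alpha$. By the Korn--Poincar\'e inequality, the mean of $|u-a_B|^2$ on a ball $B\subset U$ of radius $r$ is at most $Cr$. So if $B,B'\subset U$ have radii comparable to $r$ and $B\cap B'$ contains a ball of comparable radius, then
\begin{equation}\label{step}
|a_B-a_{B'}|\leq Cr^{1/2}\ \text{ on }B,\qquad |\nabla a_B-\nabla a_{B'}|\leq Cr^{-1/2}.
\end{equation}
Apply this to the images of $B$ under the homotheties of ratio $2^{-k}$ centered at a Lebesgue point of $u$ in $B$, and sum over $k$. We get
\begin{equation}\label{ball}
\|u-a_B\|_{L^\infty(B)}\leq Cr^{1/2}.
\end{equation}
In particular $u$ has a continuous representative in $U$, which we always use.

\begin{lemma}\label{L:john}
Consider a nonempty family of escape paths with constant $\alpha$, all ending at the same point $p$. Let $U$ be the union of the balls $\Delta(z)$, where $z$ runs over the points of these paths. Assume that $U\subset\Omega$ and that \eqref{morrey} holds. Then $U$ is a John domain with center $p$ and constant $\alpha/12$, and $d(p)/2\leq\diam U\leq Cd(p)$. For every point $z$ of one of the paths,
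\begin{equation}\label{chain}
|a_z(z)-a_p(z)|\leq Cd(p)^{1/2},\qquad|\nabla a_z-\nabla a_p|\leq Cd(z)^{-1/2}.
\end{equation}
Moreover, for $2\leq q<\infty$,
\begin{gather}
\|u-a_p\|_{L^\infty(U)}\leq Cd(p)^{1/2},\label{sup}\\
\|\nabla(u-a_p)\|_{L^q(U)}\leq C_q\|e(u)\|_{L^q(U)},\qquad
\|u-a_p\|_{L^{\frac{2N}{N-1}}(U)}\leq Cd(p)^{1/2}\|e(u)\|_{L^2(U)}.\label{korn}
\end{gather}
\end{lemma}

\begin{proof}
Let $\gamma\colon[0,\ell]\to U$ be the portion of a path going from $z$ to $p$. As $d(\gamma(t))\geq\max(\alpha t,d(z)-t)$, we have
\begin{equation}\label{comp}
\tfrac\alpha3\,(d(z)+t)\leq d(\gamma(t))\leq d(z)+t .
\end{equation}
Taking $t=\ell$ bounds the diameter of $U$. From a point of $\Delta(z)$, go straight to $z$ and then follow $\gamma$. Since $\dist(\gamma(t),U^c)\geq d(\gamma(t))/4$, this is a John curve with constant $\alpha/12$.

Let $t_0=0$ and $t_{k+1}=\min\{\ell,\,t_k+d(\gamma(t_k))/8\}$. By \eqref{comp}, the numbers $r_k=d(z)+t_k$ increase geometrically until the last step. The balls $\Delta(\gamma(t_k))$ have radii comparable to $r_k$ and lie within distance $r_k$ of $z$. By \eqref{step}, the rigid motions of two consecutive balls differ by at most $Cr_k^{1/2}$ at $z$, and their gradients by at most $Cr_k^{-1/2}$. Summing gives \eqref{chain}, and \eqref{sup} follows from \eqref{chain} and \eqref{ball}.

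Finally, \eqref{korn} consists of the Korn and Sobolev--Poincar\'e inequalities in John domains \cite{ADM,DRS,Boj}. The rigid motion in them can be taken to be $a_p$ because $\Delta(p)\subset U$ has a radius comparable to $\diam U$.
\end{proof}

\section{Separation near flat points}\label{s:sep}

In this section and the next one, $(u,K)$ is a topological almost-minimizer with gauge $h$ in $\Omega\subset\R^N$.

\subsection{Escape paths in flat balls}

A ball $B(x,r)\subset\Omega$ centered on $K$ is \emph{flat} if $\beta(x,r)\leq1/100$. A \emph{normal} of this ball is a unit vector $\nu$ such that $|(y-x)\cdot\nu|\leq r/100$ on $K\cap B(x,r)$. The associated \emph{poles} and \emph{cores} are
\[
p^\pm(x,r)=x\pm\tfrac r2\nu,\qquad C^\pm(x,r)=\{z\in\ov B(x,3r/4):\ \pm(z-x)\cdot\nu\geq r/10\}.
\]
The cores are convex, contain the poles, and are at distance at least $r/20$ from $K$. For two flat balls with normals $\nu$ and $\nu'$,
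\begin{equation}\label{overlap}
\tfrac r2\leq r'\leq r,\quad|x-x'|\leq\tfrac r{20},\quad\nu\cdot\nu'\geq0\quad\Longrightarrow\quad C^\pm(x,r)\cap C^\pm(x',r')\neq\emptyset,
\end{equation}
because both cores contain the point $x'\pm\frac r4\frac{\nu+\nu'}{|\nu+\nu'|}$.

We say that $K$ \emph{separates} a flat ball $B(x,r)$ if the poles lie in different components of $B(x,r)\setminus K$. By \eqref{overlap}, this does not depend on the normal. In this case we set $J(x,r)=+\infty$. Otherwise we define the normalized jump, in the spirit of \cite{Dav,FLS2}, by
\[
J(x,r)=r^{-1/2}\sup_\nu\ \inf_{B(x,r)}|a_{p^+}-a_{p^-}|,
\]
where the supremum is over the normals of $B(x,r)$.

\begin{lemma}\label{L:flatpath}
Let $B(x,r)$ be a flat ball with a given normal and $h(r)\leq\tau_0$. Let $y\in K\cap\ov B(x,r/20)$ and $0<s\leq r/2$, and assume that $B(y,t)$ is flat for all $t\in[s,r/2]$.
\begin{enumerate}[label=(\alph*)]
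\item Any normal of $B(y,s)$ can be oriented so that, for both signs, there is an escape path from $p^\pm(y,s)$ to $p^\pm(x,r)$.
\item If $|z-y|=d(z)=s/2$, there is an escape path from $z$ to one of the poles $p^\pm(x,r)$.
\item We have $s^{1/2}J(y,s)\geq r^{1/2}(J(x,r)-C)$. If $K$ separates $B(x,r)$, it separates $B(y,s)$.
\end{enumerate}
These paths lie in $\ov B(x,3r/4)$ and have a universal constant $\alpha_0$.
\end{lemma}

\begin{proof}
List the balls $B(y,t)$ with $t=s,2s,4s,\dots$ as long as $t<r/2$, then $B(y,r/2)$, then $B(x,r)$. Starting from the last one, orient their normals so that consecutive ones have a nonnegative scalar product. By \eqref{overlap}, any point of $C^\pm(y,s)$ is joined to $p^\pm(x,r)$ by a polygonal line having one segment in each core of the same sign. In the core of a ball of radius $t$, the distance to $K$ is at least $t/20$ and the length already travelled is at most $10t$. This gives (a).

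For (b), let $\nu$ be the normal of $B(y,s)$ and choose the sign so that $\pm(z-y)\cdot\nu\geq0$. First move from $z$ to $z\pm s\nu/4\in C^\pm(y,s)$. On this segment $d\geq s/4$.

If $K$ separates $B(x,r)$, then (c) follows from (a). Otherwise, (a) and \eqref{chain} show that $|a_{p^\pm(y,s)}-a_{p^\pm(x,r)}|\leq Cr^{1/2}$ on $B(y,s)$, which gives (c).
\end{proof}

For a flat ball with $h(r)\leq\tau_0$, let $U^\pm(x,r)$ be the John domain that Lemma~\ref{L:john} associates with all the escape paths of constant $\alpha_0$ which lie in $\ov B(x,3r/4)$ and end at $p^\pm(x,r)$. Then $U^\pm(x,r)\subset B(x,r)\setminus K$. If $z\in B(x,r/40)\setminus K$ and $y$ is a point of $K$ nearest to $z$, part (b) gives
\begin{equation}\label{access}
B(y,t)\text{ flat for all }t\in[2d(z),r/2]\quad\Longrightarrow\quad z\in U^+(x,r)\cup U^-(x,r).
\end{equation}

\subsection{Flatness under a small energy}

\begin{lemma}\label{L:flat}
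For every $\theta\in(0,\theta_0]$ there exists $\eps_1(\theta)>0$ such that, if $\beta(x,r)\leq\beta_0$ and $\omega(x,r)+h(r)\leq\eps_1(\theta)$, then $\beta(x,\theta r)\leq\beta_0$ and $B(x,t)$ is flat for all $t\in[\theta r,r]$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(u_j,K_j)$ with $B(x,r)=B_1$ whose elastic energies in $B_1$ and gauges $h_j(1)$ tend to $0$. By Theorem~\ref{T:lim}, a subsequence of $K_j$ converges to a minimal set, to which Lemma~\ref{L:allard} applies. For large $j$ we have $\beta_{K_j}(0,\theta)\leq\beta_0$ by \eqref{limflat}. Also $\beta_{K_j}(0,t)\leq10^{-3}+o(1)$ uniformly for $t\in[\theta,c_0/2]$, and $\beta_{K_j}(0,t)\leq2\beta_0/c_0\leq1/100$ for $t\in[c_0/2,1]$. This is a contradiction.
\end{proof}

\subsection{Decay of the energy for separating minimizers}

The following proposition is close to the decay estimate of \cite{LL1}, which builds on the stopping time method of \cite{Lem}. We need it for topological minimizers. Lemma~\ref{L:flat} allows us to stop on the energy instead of the flatness, and this shortens the proof.

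\begin{proposition}\label{P:decay}
There exist $\theta\in(0,\theta_0]$ and $\eps_2>0$ such that the following holds. If $(u,K)$ is a topological minimizer in $B_1$ such that $0\in K$, $\beta(0,1)\leq\beta_0$, $\omega(0,1)\leq\eps_2$ and $K$ separates $B_1$, then $\omega(0,\theta)\leq\frac12\omega(0,1)$.
\end{proposition}

\begin{proof}
Set $r_1=\theta_0/40$ and $\eps_1=\eps_1(\theta_0)$. The constant $\theta\leq r_1/4$ is chosen at the end. Assume that $(u_j,K_j)$ are counterexamples whose energies $E_j=\int_{B_1}W(u_j)$ tend to $0$; necessarily $E_j>0$. Along a subsequence, $K_j$ converges to a minimal set $K$ as in Lemma~\ref{L:allard}. Let $V^\pm$ be the two components of $B_{\theta_0}\setminus K$.

For large $j$, the vertical direction of the graph is a normal of $B_{\theta_0}$ for $K_j$, with poles $p^\pm\in V^\pm$, and $K_j$ separates $B_{\theta_0}$ by Lemmas~\ref{L:flat} and~\ref{L:flatpath}. Let $V_j^+$ be the component of $B_{\theta_0}\setminus K_j$ containing $p^+$, and let $V_j^-$ be the union of the other components. Every compact subset of $V^\pm$ lies in $V_j^\pm$ for large $j$.

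\medskip\noindent\emph{Step 1: stopping time.}
For $y\in K_j\cap\ov B_{2r_1}$, let
\[
s_j(y)=\sup\{t\in(0,\theta_0/2]:\ \omega_{u_j}(y,t)>\eps_1\},\qquad\sup\emptyset=0 .
\]
We call $B(y,s_j(y))$ a \emph{bad ball} if $s_j(y)>0$. It satisfies
\begin{equation}\label{bad}
\eps_1s_j(y)^{N-1}\leq\int_{B(y,s_j(y))}W(u_j)\leq E_j,
\end{equation}
so the radii of the bad balls tend to $0$ uniformly. By \eqref{limflat}, $\beta_{K_j}(y,\theta_0/2)\leq\beta_0$. Iterating Lemma~\ref{L:flat}, we find that $B(y,t)$ is flat for all $t\in(s_j(y),\theta_0/2]$. Let $U_j^\pm\subset V_j^\pm$ be the John domains $U^\pm(0,\theta_0)$ of $K_j$. By \eqref{access}, each point of $B_{r_1}\setminus K_j$ lies in a bad ball or in $U_j^+\cup U_j^-$.

Let $a_j^\pm$ be the rigid motions of $u_j$ at $p^\pm$, and put $w_j=E_j^{-1/2}(u_j-a_j^\pm)$ on $V_j^\pm$. By \eqref{korn},
\begin{equation}\label{wbound}
\|\nabla w_j\|_{L^2(U_j^\pm)}+\|w_j\|_{L^{2N/(N-1)}(U_j^\pm)}\leq C .
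\end{equation}
Each compact subset of $V^\pm\cap B_{r_1}$ lies in $U_j^\pm$ for large $j$. Along a subsequence, $w_j$ thus converges in $V^\pm\cap B_{r_1}$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to some $w^\pm\in H^1(V^\pm\cap B_{r_1})$. These domains are Lipschitz, so we can extend $w^\pm$ to $H^1(B_{r_1})$. We may also assume that $W(w_j)\,dx\rightharpoonup\mu$ in $B_{r_1}$, where $\mu(B_{r_1})\leq1$.

\medskip\noindent\emph{Step 2: comparison.}
Let $s<r_1$ with $\mu(\dd B_s)=0$, and let $\psi^\pm\in H^1(B_{r_1})$ be equal to $w^\pm$ outside $B_s$. We claim that
\begin{equation}\label{claim}
\sum_\pm\int_{V^\pm\cap B_s}W(w^\pm)\leq\mu(B_s)\leq\sum_\pm\int_{V^\pm\cap B_s}W(\psi^\pm).
\end{equation}
The first inequality is lower semicontinuity. For the second one, fix a small $\delta>0$ and set $R=\ov B_{s+\delta}\setminus B_s$ and $R'=\ov B_{s+2\delta}\setminus B_{s-\delta}\subset B_{r_1}$. Among the bad balls meeting $R$, choose disjoint ones $B(y_i,s_i)$ such that $Z_j=\bigcup_iB(y_i,5s_i)$ contains all of them. For large $j$ we have $Z_j\subset R'$, and by \eqref{bad}
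\begin{equation}\label{wall}
\sum_is_i^{N-1}\leq\eps_1^{-1}E_j\int_{R'}W(w_j).
\end{equation}
The balls $B(y_i,5s_i)$ can accumulate only on $K_j$, so $L_j=K_j\cup\bigcup_i\dd B(y_i,5s_i)$ is relatively closed.

Let $\psi_j=\psi^\pm$ on $V_j^\pm$. This field belongs to $H^1(B_{r_1}\setminus K_j)$, because $V_j^+$ and $V_j^-$ are disjoint open sets. Let $\varphi\in C_c^\infty(B_{s+\delta};[0,1])$ be equal to $1$ on $B_s$. Define $v_j=0$ in $Z_j$,
\[
v_j=a_j^\pm+E_j^{1/2}\bigl(\varphi\psi_j+(1-\varphi)w_j\bigr)\quad\text{in }(V_j^\pm\cap B_{r_1})\setminus Z_j,
\]
and $v_j=u_j$ elsewhere. Since $L_j\supset K_j$, the pair $(v_j,L_j)$ is a topological competitor. We write the minimality inequality, divide by $E_j$ and use \eqref{wall}:
\[
\int_{B_s}W(w_j)\leq\int_{B_s}W(\psi_j)+C\int_{R'}\bigl(W(w_j)+W(\psi_j)\bigr)+C(\delta)\int_{R\setminus Z_j}|w_j-\psi_j|^2 .
\]
The last integral tends to $0$. Indeed $w_j-\psi_j\to0$ in $L^2$ on compact subsets of $R\setminus K$, and $R\setminus(Z_j\cup K_j)\subset U_j^+\cup U_j^-$, so \eqref{wbound} makes the integrands equi-integrable. Letting $j\to\infty$ and then $\delta\to0$, we obtain \eqref{claim}.

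\medskip\noindent\emph{Step 3: conclusion.}
By \eqref{claim}, $w^\pm$ is a weak solution of $\operatorname{div}\A e(w^\pm)=0$ in $V^\pm\cap B_{r_1}$ with zero traction on $K$. As $K$ is smooth with uniform bounds, Korn's inequality and boundary regularity for this problem \cite{ADN} give $W(w^\pm)\leq C$ in $V^\pm\cap B_{r_1/2}$. Taking $\psi^\pm=w^\pm$ in \eqref{claim}, we deduce that $\mu(\ov B_\theta)\leq C_1\theta^N$, where $C_1$ depends only on $N$ and $\A$. Hence $\limsup_j\omega_{u_j}(0,\theta)/E_j\leq C_1\theta$. This is a contradiction for $\theta=\min(r_1,C_1^{-1})/4$.
\end{proof}

\subsection{From a large jump to separation}

We now fix $\theta$ as in Proposition~\ref{P:decay}, and set $\eps_3=\min(\eps_2,\eps_1(\theta)/2)$.

\begin{lemma}\label{L:persist}
There exists $\tau_1>0$ such that, if
\begin{equation}\label{good}
\beta(x,r)\leq\beta_0,\qquad\omega(x,r)\leq\eps_3,\qquad h(r)\leq\tau_1,\qquad J(x,r)\geq\tau_1^{-1},
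\end{equation}
then \eqref{good} also holds with $\theta r$ in place of $r$, and $B(x,t)$ is flat for all $t\in(0,r]$.
\end{lemma}

\begin{proof}
If $\tau_1\leq\eps_3$, Lemma~\ref{L:flat} shows that $\beta(x,\theta r)\leq\beta_0$ and that $B(x,t)$ is flat for $t\in[\theta r,r]$. Since $\theta\leq1/4$, Lemma~\ref{L:flatpath}(c) gives $J(x,\theta r)\geq2(\tau_1^{-1}-C)\geq\tau_1^{-1}$ for small $\tau_1$. It remains to show that $\omega(x,\theta r)\leq\eps_3$; the last assertion then follows by iteration.

If no $\tau_1$ works, there are pairs $(u_j,K_j)$ which satisfy \eqref{good} in $B_1$ with $\tau_1=1/j$, but $\omega_{u_j}(0,\theta)>\eps_3$. After a rotation, $e_N$ is a normal of $B_1$, and either $K_j$ separates $B_1$ or the rigid motions $a_j^\pm$ of $u_j$ at $\pm e_N/2$ satisfy $|a_j^+-a_j^-|\geq j/2$ on $B_1$. Let $(u,K)$ be a limit given by Theorem~\ref{T:lim}. It is a topological minimizer in $B_1$ with $0\in K$, $\beta(0,1)\leq\beta_0$ and $\omega(0,1)\leq\eps_3$.

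Suppose that $\pm e_N/2$ lie in the same component $O$ of $B_1\setminus K$. Then $K_j$ does not separate $B_1$ for large $j$. Moreover there are rigid motions $a_j$ such that $u_j-a_j$ is bounded in $L^2$ on both balls $\ov B(\pm e_N/2,1/8)\subset O$. So $a_j^+-a_j$ and $a_j^--a_j$ are bounded, which is impossible.

Thus $K$ separates $B_1$, and Proposition~\ref{P:decay} gives $\omega_u(0,\theta)\leq\eps_3/2$. But $\omega_{u_j}(0,\theta)\to\omega_u(0,\theta)$ by Theorem~\ref{T:lim}(iii), a contradiction.
\end{proof}

Let $\lambda\in(0,1)$ be defined by $\theta^\lambda=1/2$.

\begin{definition}\label{D:reg}
A ball $B(x,r)$ with $x\in K$ and $h(r)\leq\tau_0$ is \emph{regular} if, for all $y\in K\cap B(x,r)$:
\begin{enumerate}[label=(\alph*)]
\item for all $t\in(0,r]$, the ball $B(y,t)$ lies in $\Omega$, is flat, and is separated by $K$;
\item $\beta(y,t)\to0$ as $t\to0$;
\item in the case $h=0$, we have $\omega(y,t)\leq(t/r)^\lambda$ for all $t\in(0,r]$.
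\end{enumerate}
\end{definition}

By \eqref{access}, a regular ball satisfies
\begin{equation}\label{two}
B(x,r/40)\setminus K\subset U^+(x,r)\cup U^-(x,r)\subset B(x,r)\setminus K,\qquad U^+(x,r)\cap U^-(x,r)=\emptyset .
\end{equation}

\begin{theorem}\label{T:eps}
There exists $\eps_0>0$ such that, if $B(x,r)$ is flat and
\[
\beta(x,r)+\omega(x,r)+h(r)+J(x,r)^{-1}\leq\eps_0,
\]
then $B(x,r/80)$ is regular.
\end{theorem}

\begin{proof}
Let $y\in K\cap\ov B(x,r/20)$. We have $\beta(y,r/2)+\omega(y,r/2)\leq C\eps_0$, and $J(y,r/2)\geq\eps_0^{-1}-C$ by Lemma~\ref{L:flatpath}(c). For small $\eps_0$, Lemma~\ref{L:persist} shows that $B(y,t)$ is flat for all $t\leq r/2$.

We claim that $K$ separates every such ball $B(y,t)$ contained in $B(x,r/40)$. If $K$ separates $B(x,r)$, this is Lemma~\ref{L:flatpath}(c). Otherwise, choose a normal of $B(x,r)$ for which the rigid motions $a^\pm$ at the poles satisfy $|a^+-a^-|\geq r^{1/2}/(2\eps_0)$ on $B(x,r)$. Consider the sets
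\[
F^\pm=\{z\in B(x,r/40)\setminus K:\ |u(z)-a^\pm(z)|\leq Cr^{1/2}\},
\]
with the constant of \eqref{sup}. They are relatively closed in $B(x,r/40)\setminus K$, and disjoint if $\eps_0$ is small. They contain $U^\pm(x,r)\cap B(x,r/40)$, so they cover $B(x,r/40)\setminus K$ by \eqref{access}. By Lemma~\ref{L:flatpath}(a), one pole of $B(y,t)$ lies in $F^+$ and the other in $F^-$. This proves the claim, hence property (a) of Definition~\ref{D:reg}.

Let $s=r/80$ and $y\in K\cap B(x,s)$. The ball $B(y,s)$ is separated and $\beta(y,s)+\omega(y,s)\leq C\eps_0$. So all the balls $B(y,\theta^ks)$, $k\geq0$, satisfy \eqref{good}. If $h=0$, Proposition~\ref{P:decay} gives $\omega(y,\theta^ks)\leq C\eps_02^{-k}$, and (c) follows for small $\eps_0$.

For a general gauge, take any limit of rescalings at $y$ along radii $\theta^{k_j}s\to0$. It is a global minimizer for which every ball $B_{\theta^m}$, $m\in\mathbb Z$, is separated and satisfies $\beta\leq\beta_0$ and $\omega\leq\eps_3$. Iterating Proposition~\ref{P:decay} from arbitrarily large scales shows that its elastic energy vanishes. Its crack is then a minimal set, and Lemma~\ref{L:allard}, applied at arbitrarily large scales, shows that it is a hyperplane. This proves (b).
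\end{proof}

\section{The size of the exceptional set}\label{s:size}

\subsection{Regular balls at all scales and locations}

\begin{lemma}\label{L:spots}
Let $(u,K)$ be a topological minimizer and let $O\subset\Omega$ be an open set which meets $K$. There are balls $B(y_k,r_k)\subset O$ centered on $K$ such that $\omega(y_k,r_k)\to0$ and $(K-y_k)/r_k$ converges in $B_1$ to a hyperplane, with $\beta(y_k,r_k)\to0$.
\end{lemma}

\begin{proof}
Since $W(u)\in L^1_{\rm loc}$, we have $\omega(x,r)\to0$ at $\HH^{N-1}$-almost every $x\in K\cap O$. A blow-up limit at such a point is a nonempty minimal set. It is rectifiable and satisfies \eqref{AR}, so at one of its points its own blow-ups converge to a hyperplane in local Hausdorff distance. We conclude by a diagonal argument.
\end{proof}

We will twice use the following classical way of opening a hole; see \cite{Dav,LL2}.

\begin{remark}\label{R:hole}
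Let $P=\{x_N=0\}$, and let $(u_j,K_j)$ be pairs in $B_1$ such that $K_j\to P$ and $u_j\to0$ in $H^1_{\rm loc}(B_1\setminus P)$. Fix a small $\delta>0$ and a smooth function $\varphi(x_N)$ equal to $0$ for $|x_N|\leq\delta/2$ and to $1$ for $|x_N|\geq\delta$. Replace $u_j$ by $\varphi u_j$ in $B_{1/2}$, and $K_j$ by
\[
(K_j\setminus B_{1/2})\cup\{x\in\dd B_{1/2}:|x_N|\leq\delta\}.
\]
For large $j$ this gives a pair, whose Griffith energy in $\ov B_{1/2}$ is at most $C\delta+o(1)$.
\end{remark}

\begin{proposition}\label{P:por}
There exist $c_1\in(0,1)$ and $\tau_2>0$ such that every ball $B(x,r)\subset\Omega$ with $x\in K$ and $h(r)\leq\tau_2$ contains a regular ball of radius $c_1r$.
\end{proposition}

\begin{proof}
Otherwise there are pairs $(u_j,K_j)$ with $0\in K_j$ and $h_j(1)\leq1/j$ for which $B_1$ contains no regular ball of radius $\geq1/j$. Extract a limit by Theorem~\ref{T:lim} and apply Lemma~\ref{L:spots} to it, with $O=B_{1/2}$. For each $k$, take $j$ very large and rescale $(u_j,K_j)$ by the factor $r_k$ at a point of $K_j$ close to $y_k$. After a rotation we obtain a new sequence, still denoted by $(u_j,K_j)$, such that $0\in K_j$,
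\[
K_j\to P=\{x_N=0\}\text{ in }B_1,\qquad\beta_{K_j}(0,1)+\omega_{u_j}(0,1)+h_j(1)\to0,
\]
and the largest radius of a regular ball in $B_1$ tends to $0$. By Theorem~\ref{T:eps}, $K_j$ does not separate $B_1$ for large $j$.

Let $a_j^\pm$ be the rigid motions of $u_j$ at $\pm e_N/2$, and let $b_j=a_j^+-a_j^-$. By Korn's inequality, $u_j-a_j^\pm\to0$ in $H^1_{\rm loc}(B_1\cap\{\pm x_N>0\})$.

Suppose first that $b_j\to0$ along a subsequence. Then Remark~\ref{R:hole} applies to $u_j-a_j^+$. As $K_j$ does not separate $B_1$, the resulting competitor is topological, by Remark~\ref{R:top} with $O_1=B_{1/2}$. So $\HH^{N-1}(K_j\cap B_{1/2})\leq C\delta+o(1)$, which contradicts \eqref{AR} for small $\delta$.

We may therefore assume that $\|b_j\|$ is bounded from below, and that $b_j/\|b_j\|$ converges to a nonzero rigid motion $b$. A skew-symmetric matrix cannot have rank one, so $b$ does not vanish identically on $P\cap B_{1/2}$. Hence there are $y\in P\cap B_{1/2}$ and $c>0$ such that $|b_j|\geq c$ on a fixed neighborhood of $y$, for large $j$. Take $y_j\in K_j$ tending to $y$, and fix a small $s>0$. The rigid motions of $u_j$ at $y_j\pm se_N/2$ differ from $a_j^\pm$ by $o(1)$. Thus $\liminf_jJ(y_j,s)\geq cs^{-1/2}$, while $\beta(y_j,s)+\omega(y_j,s)+h_j(s)\to0$. If $s$ is small enough, Theorem~\ref{T:eps} shows that $B(y_j,s/80)$ is regular for all large $j$, a contradiction.
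\end{proof}

For $x\in K$, let $\rho(x)\in[0,\infty]$ be the supremum of the radii $r$ such that $B(x,r)$ is regular, with $\rho(x)=0$ if there is none. A ball centered on $K$ and contained in a regular ball is regular, so $\rho(y)\geq\rho(x)-|x-y|$. In particular
\[
\Sigma=\{x\in K:\rho(x)=0\}
\]
is relatively closed. We pass from Proposition~\ref{P:por} to a dimension bound by the porosity argument used in the scalar case \cite{Dav,Rig}.

\begin{corollary}\label{C:count}
There exists $\eta\in(0,1)$ such that, if $B(x,2r)\subset\Omega$, $h(2r)\leq\tau_2$ and $0<t\leq r$, then $\{\rho\leq t\}\cap B(x,r)$ is covered by $C(r/t)^{N-1-\eta}$ balls of radius $t$.
\end{corollary}

\begin{proof}
Let $t_k=(c_1/8)^kr/2$, $S_k=\{\rho\leq t_k\}\cap B(x,r+2t_k)$ and $m_k=\HH^{N-1}(S_k)$. Let $(y_i)$ be a maximal $t_k$-separated family in $S_{k+1}$, with $n_k$ elements. By \eqref{AR}, $m_{k+1}\leq Cn_kt_k^{N-1}$.

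The sets $K\cap B(y_i,t_k/2)$ are disjoint and contained in $S_k$. Each ball $B(y_i,t_k/2)$ contains a regular ball $B(z_i,c_1t_k/2)$, and $\rho>t_{k+1}$ on $K\cap B(z_i,c_1t_k/4)$. By \eqref{AR} again, $n_kt_k^{N-1}\leq C(m_k-m_{k+1})$.

Therefore $m_{k+1}\leq C(m_k-m_{k+1})$, which gives $m_k\leq C\sigma^kr^{N-1}$ for a constant $\sigma<1$. It follows that $n_k\leq C\sigma^k(r/t_k)^{N-1}$, and the balls $B(y_i,t_k)$ cover $S_{k+1}$.
\end{proof}

\subsection{Local John domains in any dimension}

\begin{proof}[Proof of Theorem~\ref{T1}]
The dimension bound follows from Corollary~\ref{C:count}. Let $x_0\in K\setminus\Sigma$ and choose $r_0$ such that $B(x_0,80r_0)$ is regular. For $r\leq r_0$, the domains $U^\pm=U^\pm(x_0,40r)$ satisfy the required inclusions by \eqref{two}.

Let $a^\pm$ be the rigid motions at their centers. By \eqref{sup}, $|u-a^\pm|\leq Cr^{1/2}$ on $U^\pm$. By Lemma~\ref{L:flatpath}(a) and \eqref{chain}, $|\nabla a^\pm|\leq Cr^{-1/2}+M_0$, where $M_0$ bounds the gradients of the rigid motions at the poles of $B(x_0,80r_0)$. So the oscillation of $u$ on $U^\pm$ is at most $C(r^{1/2}+M_0r)$.

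Among any three traces at $x_0$, two belong to the same set $\ov{u(U^+)}$ or $\ov{u(U^-)}$. Letting $r\to0$, we see that they cannot all be distinct.

By \eqref{sup} and \eqref{korn}, $u\in L^\infty(U^\pm)\cap H^1(U^\pm)$. The same holds on small balls disjoint from $K$, by \eqref{ball}. A finite covering gives $u\in L^\infty(V)\cap H^1(V\setminus K)$, and $u\in SBV^2(V)$ by \cite[Proposition 4.4]{AFP}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Creg}]
In this setting, \cite[Theorem 1.1]{LL1} states that $K$ is a $C^{1,\gamma}$ hypersurface near $x_0$ provided that, for some $r$, it separates $B(x_0,r)$ and the sum of $h(r)$ and of the bilateral flatness of $K$ in $B(x_0,r)$ is below a constant depending on $N$ and $\alpha$. For a separating set, the bilateral flatness is at most $2\beta(x_0,r)$ \cite[Section 2]{LL1}. By Definition~\ref{D:reg}(a) and (b), these hypotheses hold at every $x_0\in K\setminus\Sigma$ for small $r$.
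\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $\tau=\tau_2$. For $z\in B(x_0,2r)$, set
\[
\delta(z)=\min\Bigl\{r,\ \inf_{y\in K}\bigl(|z-y|+\rho(y)\bigr)\Bigr\}.
\]
This function is $1$-Lipschitz and vanishes exactly on $\Sigma$. By Corollary~\ref{C:count}, applied in $B(x_0,3r)$, for $0<t\leq r$
\begin{equation}\label{deltacount}
\{\delta\leq t\}\text{ is covered by }C(r/t)^{N-1-\eta}\text{ balls of radius }t .
\end{equation}
By Vitali's lemma, we can cover $B(x_0,r)\setminus\Sigma$ by balls $D_i=B(z_i,\delta_i/1000)$ centered in this set, where $\delta_i=\delta(z_i)$, so that the balls $B(z_i,\delta_i/5000)$ are disjoint. The balls $B(z_i,\delta_i/2)$ have bounded overlap because $\delta$ is $1$-Lipschitz. By \eqref{deltacount}, at most $C(r/t)^{N-1-\eta}$ of the $\delta_i$ belong to $[t/2,t]$.

If $D_i$ does not meet $K$, we keep it as one of our domains. Otherwise pick $y\in K\cap D_i$. Then $\rho(y)>\delta_i/2$, and we keep the two domains $U^\pm(y,\delta_i/4)$. By \eqref{two}, they are disjoint, cover $D_i\setminus K$ and lie in $B(z_i,\delta_i/2)$. In both cases the diameters are comparable to $\delta_i$, so \eqref{count} holds.

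The set $K'=B(x_0,r)\cap(K\cup\bigcup_i\dd D_i)$ is relatively closed, since the spheres accumulate only on $\Sigma$. Also $\HH^{N-1}(K')\leq Cr^{N-1}+C\sum_i\delta_i^{N-1}\leq Cr^{N-1}$. Each component of $B(x_0,r)\setminus K'$ lies in some $D_i\setminus K$, hence in one of our domains. On this component, let $a$ be the rigid motion of that domain. By \eqref{ball}, \eqref{sup}, Korn's inequality and the bounded overlap,
\[
|u-a|\leq Cr^{1/2},\qquad\int_{B(x_0,r)\setminus K'}|\nabla(u-a)|^q\leq C_q\int_{B(x_0,2r)}|e(u)|^q\quad(q\geq2).
\]
With $q=2$, \eqref{AR} and \cite[Proposition 4.4]{AFP}, this proves the assertions on $v=u-a$.

Finally assume that $h=0$. As in \cite{DPF}, we deduce higher integrability from porosity. Let $z\in B(x_0,2r)\setminus K$, $d=d(z)$ and $\delta=\delta(z)$. Interior estimates for the system $\operatorname{div}\A e(u)=0$ give $|e(u)(z)|^2\leq Cd^{-N}\int_{B(z,d)}W(u)$. We claim that
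\[
|e(u)(z)|^2\leq Cd^{\lambda-1}\delta^{-\lambda}.
\]
If $d>\delta/4$, this follows from \eqref{AR}. Otherwise, let $y\in K$ be nearest to $z$. The ball $B(y,\delta/2)$ is regular, so $\omega(y,2d)\leq(4d/\delta)^\lambda$, and the claim follows as well.

On $B(x_0,2r)$, the function $d^{-s}$ is integrable for $s<1$ by \eqref{AR}, and $\delta^{-s}$ is integrable for $s<1+\eta$ by \eqref{deltacount}. By H\"older's inequality, $e(u)\in L^q(B(x_0,2r))$ whenever
\[
\frac q2\Bigl(1-\lambda+\frac\lambda{1+\eta}\Bigr)<1,
\]
and this allows some $q>2$.
\end{proof}

\section{Escape paths and components in the plane}\label{s:plane}

From now on $N=2$. The scheme of the first two subsections is that of Bonnet and David \cite{BD,Dav}, adapted to the Griffith energy in \cite{LLL}. What is new is the case of a half-plane. We include the whole plane, since the same proof covers it.

\subsection{No bounded component}

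\begin{lemma}\label{L:nobubble}
Let $H$ be the plane or an open half-plane, and let $(u,K)$ be a topological minimizer in $H$. Then $H\setminus K$ has no bounded component $F$ with $\HH^1(\dd F\cap\dd H)=0$.
\end{lemma}

\begin{proof}
Suppose that $F$ is such a component. The boundary of $\ov F$ has positive length and $\HH^1(\Sigma)=0$, so this boundary contains the center $x\in K$ of a regular ball $B(x,r)$. By \eqref{two}, exactly one of the domains $U^\pm(x,r)$ lies in $F$. Take balls $B(y_k,r_k)\subset B(x,r/40)$ as in Lemma~\ref{L:spots}. By Lemma~\ref{L:flatpath}(a), each of them has exactly one pole in $F$.

Subtract from $u$ the rigid motion at the other pole, and then replace $u$ by $0$ in $F$. After rescaling $B(y_k,r_k)$ to $B_1$, Korn's inequality shows that the resulting pairs satisfy the hypotheses of Remark~\ref{R:hole}. Fix $\delta$ small and then $k$ large, and open the hole in $B=B(y_k,r_k/2)$. By \eqref{AR}, the energy decreases by some amount $\sigma>0$.

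It remains to make this modification compactly supported in $H$. Cover the compact set $\dd F\cap\dd H$ by finitely many disks, with closures disjoint from $\ov B$ and total perimeter less than $\sigma$, and let $Z$ be their union. Undo the replacement of $u$ by $0$ in $F\cap Z$, and add $\ov F\cap\dd Z$ to the crack. The modification now takes place in the compact set $(\ov F\setminus Z)\cup\ov B$, which lies in a disk compactly contained in $H$, and the energy still decreases.

Let $O_1=(F\setminus\ov Z)\cup B$. The part of $\dd O_1$ outside the new crack is an arc of $\dd B$ disjoint from $K$. By Remark~\ref{R:top} the competitor is topological, which is a contradiction.
\end{proof}

\subsection{Escape paths up to the boundary}

\begin{proposition}\label{P:escape}
There exists $\kappa_0\geq1$, depending only on $\A$, such that the following holds for every topological almost-minimizer in $\Omega\subset\R^2$. If $0<d(z)<2r$, $B(z,2\kappa_0r)\subset\Omega$ and $h(\kappa_0r)\leq\kappa_0^{-1}$, there is an escape path with constant $\kappa_0^{-2}$ and length at most $\kappa_0r$ from $z$ to a point $z'$ with $r\leq d(z')<2r$.

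For a Dirichlet minimizer, the same conclusion holds in $\R^2\setminus K$ for all $r\leq\kappa_0^{-1}$ and all $z\in\R^2$ with $0<d(z)<2r$, where $\kappa_0$ may now depend on the minimizer.
\end{proposition}

\begin{proof}
It suffices to prove the following doubling property: $z$ can be joined to a point where $d=2d(z)$ by a curve of length at most $\kappa_0d(z)/2$ on which $d\geq d(z)/\kappa_0$. Here we assume that $B(z,\kappa_0d(z))\subset\Omega$ and $h(\kappa_0d(z))\leq\kappa_0^{-1}$ in the first case, and that $d(z)\leq\kappa_0^{-1}$ in the second one. The escape path is obtained by concatenating such curves until $d\geq r$.

Suppose that the doubling property fails for each $\kappa_0=j$, and rescale so that $z=0$ and $d(z)=1$. We get pairs $(u_j,K_j)$ and domains $\Omega_j$. Along a subsequence, $\Omega_j$ converges to a set $H$ which is the plane or, in the Dirichlet case only, a half-plane. Also $K_j$ converges in $\R^2$ to a closed set $K\subset\ov H$, and by Theorem~\ref{T:lim} the set $K\cap H$ is the crack of a topological minimizer in $H$.

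Let $F$ be the component of $\R^2\setminus K$ containing $0$. We have $\dist(\cdot,K)\leq2$ on $F$, since otherwise a fixed curve in $F$ would give the doubling property for large $j$. In particular $F$ does not meet $\R^2\setminus\ov H$. Being open, it is contained in $H$, and it is a component of $H\setminus K$.

\medskip\noindent\emph{Step 1: if $F$ is unbounded, it stays within bounded distance of $\dd H$.}
Let $z\in F$ and $R\geq4$ be such that $B(z,10R)\subset H$, and pick $x\in K$ with $|x-z|\leq2$. The set $F\cap B(x,R)$ contains a curve of diameter at least $R/4$. Cover $B(x,R)\setminus K$ by the John domains of Theorem~\ref{T2}. Those which meet the curve lie in $F$. They contain no disk of radius greater than $2$, so their diameters are bounded by a constant. Summing \eqref{count} over dyadic scales, we see that the sum of these diameters is at most $CR^{1-\eta}$. Hence $R/4\leq CR^{1-\eta}$, and $R$ is bounded.

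Together with Lemma~\ref{L:nobubble}, this rules out $H=\R^2$. We are left with the Dirichlet case, and we choose coordinates such that $H=\{x_2>0\}$.

\medskip\noindent\emph{Step 2: a comparison inequality.}
The rescaled data $g_j$ satisfy $\|\nabla g_j\|_\infty\to0$. Given a bounded convex open set $D$, replace $u_j$ by $g_j$ in $D$, and $K_j$ by $(K_j\setminus D)\cup(\dd D\cap\ov\Omega_j)$. Minimality gives $\HH^1(K_j\cap D)\leq\HH^1(\dd D\cap\ov\Omega_j)+o(1)$. So we may assume that $\HH^1|_{K_j}\rightharpoonup\mu$ in $\R^2$, and
\begin{equation}\label{void}
\mu(D)\leq\HH^1(\dd D\cap\ov H).
\end{equation}
By Theorem~\ref{T:lim}, $\mu=\HH^1|_K$ in $H$. By \eqref{ARb}, $\mu$ has a uniform lower density at all points of $K$, so $\mu\geq c\,\HH^1|_K$ in $\R^2$ for some $c\in(0,1)$.

\medskip\noindent\emph{Step 3: $F$ is bounded.}
Otherwise $F\subset\{0<x_2<T\}$ for some $T$ by Step 1, and the projection of $F$ on the first axis contains intervals $I$ of arbitrary length $\ell$. Let $D=I\times(-1,T+1)$. Each vertical line above $I$ meets $\dd F\subset K$ in at least two points, one of which is in $H$. Hence $\HH^1(K\cap D)\geq2\ell$ and $\HH^1(K\cap D\cap H)\geq\ell$, so $\mu(D)\geq(1+c)\ell$. But \eqref{void} gives $\mu(D)\leq\ell+2(T+1)$, which is impossible for large $\ell$.

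\medskip\noindent\emph{Step 4: conclusion.}
Let $Q$ be the closed convex hull of $F$. Apply \eqref{void} to the $\eps$-neighborhood of $Q$. Its boundary has length $\HH^1(\dd Q)+2\pi\eps$ and contains a translate of $Q\cap\dd H$ lying outside $\ov H$. Letting $\eps\to0$, we get $\mu(Q)\leq\HH^1(\dd Q\cap H)$.

Since $F$ is connected, a line $\Lambda$ which meets the interior of $Q$ also meets $F$. The two extreme points of $\ov{\Lambda\cap F}$ are distinct points of $\dd F$, and each of them is in $H$ if the corresponding endpoint of $\Lambda\cap Q$ is. Thus $\card(\Lambda\cap\dd Q\cap H)\leq\card(\Lambda\cap\dd F\cap H)$. Integrating over all lines, we obtain by Crofton's formula
\[
\mu(Q)\leq\HH^1(\dd Q\cap H)\leq\HH^1(\dd F\cap H)=\mu(\dd F\cap H).
\]
Therefore $\mu(\dd F\cap\dd H)=0$, and so $\HH^1(\dd F\cap\dd H)=0$. This contradicts Lemma~\ref{L:nobubble}.
\end{proof}

\subsection{At most five components}

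\begin{proposition}\label{P:five}
If $(u,K)$ is a global minimizer in $\R^2$, then $\R^2\setminus K$ has at most five connected components.
\end{proposition}

\begin{proof}
Suppose that there are at least six. By Proposition~\ref{P:escape}, a fixed point of each of them is the origin of arbitrarily long escape paths. Rescale by factors tending to infinity and pass to the limit. We obtain a global minimizer, still denoted by $(u,K)$, with $0\in K$, and six $1$-Lipschitz curves $\gamma_i\colon[0,\infty)\to\R^2$ starting at $0$ such that $d(\gamma_i(t))\geq\kappa_0^{-2}t$. They lie in different components, because a curve joining two of them in $\R^2\setminus K$ would also join them before the limit. So $\R^2\setminus K$ has six unbounded components whose closures contain $0$.

Let $\eps\in(0,1)$. Each of these components contains a simple polygonal arc crossing the annulus $\ov B_2\setminus B_\eps$, and the six arcs cut the annulus into six Jordan quadrilaterals. In each quadrilateral $K$ separates the two polygonal sides, so it contains a continuum joining the two circular sides. A continuum of finite length is connected by rectifiable arcs. Hence there are six disjoint simple arcs $\sigma_i\colon[0,1]\to K$, parametrized by arclength, with $|\sigma_i(0)|=\eps$.

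By Cauchy's formula, the convex hull of $\bigcup_i\sigma_i([0,t])$ has perimeter
\[
\Pi(t)=\int_{\mathbb S^1}\phi(t,\xi)\,d\HH^1(\xi),\qquad\text{where}\quad\phi(t,\xi)=\max_i\max_{s\leq t}\sigma_i(s)\cdot\xi .
\]
The function $\phi$ is Lipschitz. For a fixed $t$, let $I_i=\{\xi\in\mathbb S^1:\phi(t,\xi)=\sigma_i(t)\cdot\xi\}$. The points $\sigma_i(t)$ are distinct, so these sets have finite intersections and $\sum_i\HH^1(I_i)\leq2\pi$. Outside their union, $\dd_t\phi=0$. For $\xi\in I_i$, the nonnegative function $\phi(\cdot,\xi)-\sigma_i(\cdot)\cdot\xi$ vanishes at $t$, so $\dd_t\phi=\sigma_i'(t)\cdot\xi$ whenever both derivatives exist. For almost every $t$, concavity of the sine then gives
\[
\Pi'(t)=\sum_{i=1}^6\int_{I_i}\sigma_i'(t)\cdot\xi\,d\HH^1(\xi)\leq\sum_{i=1}^62\sin\Bigl(\frac{\min(\HH^1(I_i),\pi)}2\Bigr)\leq12\sin\frac\pi6=6 .
\]
The convex hull of the six arcs thus has perimeter at most $6+2\pi\eps$, and it contains a part of $K$ of length $6$. Taking a Hausdorff limit as $\eps\to0$, we find a compact convex set $Q$ of perimeter at most $6$ with $\HH^1(K\cap Q)\geq6$. Such a set is not contained in a line, so it has interior points.

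By Lemma~\ref{L:nobubble}, there is a point $x\in\dd Q\setminus K$. The field $u$ is smooth near $x$, and we may assume that $u(x)=0$. For small $s$, let $\varphi$ be a cutoff function equal to $0$ on $B(x,s)$ and to $1$ outside $B(x,2s)$, with $|\nabla\varphi|\leq2/s$. Set
\[
v=0\text{ in }Q,\qquad v=\varphi u\text{ outside }Q,\qquad L=(K\setminus Q)\cup(\dd Q\setminus B(x,s)).
\]
This competitor is topological by Remark~\ref{R:top}, applied to the interior of $Q$. Minimality gives
\[
6\leq\HH^1(K\cap Q)\leq\HH^1(\dd Q)-s+O(s^2)\leq6-s+O(s^2),
\]
which is false for small $s$.
\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T4}}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{T3}]
We take $\kappa$ large and $\tau$ small enough for the constructions below to take place in $B(x_0,\kappa r_0/2)$ and for Proposition~\ref{P:escape} to apply. Let $r\leq r_0$. Every point of $B(x_0,r)\setminus K$ is joined by an escape path to the set
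\[
E=\{z\in B(x_0,(\kappa_0+1)r):\ r\leq d(z)<2r\}.
\]
Given $\kappa_1\geq1$, say that two points of $E$ are \emph{linked} if they are joined by a curve of length at most $\kappa_1r$ on which $d\geq r/\kappa_1$.

There is a constant $\kappa_1$ such that, if $\kappa\geq\kappa_1$ and $\tau\leq\kappa_1^{-1}$, then among any six points of $E$ two are linked. Otherwise, take counterexamples with $\kappa_1=j$, rescaled so that $x_0=0$ and $r=1$. A subsequence converges to a global minimizer, and the six points converge to points outside its crack. By Proposition~\ref{P:five}, two of these limit points are joined by a polygonal line outside the crack. The corresponding points are then linked for large $j$, a contradiction.

Let $p_1,\dots,p_m$ be a maximal family of points of $E$ no two of which are linked. Then $m\leq5$, and every point of $E$ is linked to some $p_i$. By concatenation, each point of $B(x_0,r)\setminus K$ is joined to some $p_i$ by an escape path whose constant depends only on $\A$. Let $U_i$ be the John domain that Lemma~\ref{L:john} associates with the paths ending at $p_i$, discarding $p_i$ if there is no such path. These domains cover $B(x_0,r)\setminus K$ and lie in $B(x_0,\kappa r)\setminus K$ if $\kappa$ is large. Moreover $|u-a_{p_i}|\leq Cr^{1/2}$ on $U_i$.

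To bound $\nabla a_{p_i}$, apply Proposition~\ref{P:escape} at $p_i$ with the radius $r_0$. It gives an escape path to a point $p\in B(x_0,(2\kappa_0+1)r_0)$ with $r_0\leq d(p)<2r_0$. For all such points, $\Delta(p)$ lies in a fixed compact subset of $\Omega\setminus K$, so $|\nabla a_p|\leq M_0$ with $M_0$ independent of $r$. By \eqref{chain}, $|\nabla a_{p_i}|\leq Cr^{-1/2}+M_0$. The oscillation of $u$ on $U_i$ is therefore at most $C(r^{1/2}+M_0r)$.

The bound on the number of traces follows as in the proof of Theorem~\ref{T1}. If $h=0$, then $e(u)\in L^q_{\rm loc}(\Omega)$ by Theorem~\ref{T2}, and \eqref{korn} gives $\nabla u\in L^q(U_i)$ for each $i$. As $u$ is smooth outside $K$, we get $\nabla u\in L^q_{\rm loc}(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Here constants may depend on the minimizer. Let $B\subset\R^2$ be a disk of radius $r\leq1$. Replacing $u$ by $g$ in $B$ and $K$ by $(K\setminus B)\cup(\dd B\cap\ov\Omega)$, we find that $\int_B|e(u)|^2\leq C_*r$. So \eqref{morrey} holds in all open subsets of $\R^2\setminus K$ of small diameter, whether or not they meet $\dd\Omega$.

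Let $x_0\in K$ and $r\leq r_0$, where $r_0$ is small. We repeat the previous proof with the second part of Proposition~\ref{P:escape}. This time we let $(p_i)$ be a maximal $r/2$-separated family in $E$. It has at most $C\kappa_0^2$ elements, and each point of $E$ is joined to one of them by a segment of length at most $r/2$ on which $d\geq r/2$. We obtain a covering of $B(x_0,r)\setminus K$ by at most $C\kappa_0^2$ John domains contained in $\R^2\setminus K$, on each of which the oscillation of $u$ is at most $Mr^{1/2}$. This bounds the number of traces at $x_0$.

Finally, cover the compact set $K$ by finitely many disks $B(x_0,r_0)$ centered on $K$, and the rest of $\ov\Omega$ by finitely many small disks whose closures do not meet $K$. Then $\ov\Omega\setminus K$ is covered by finitely many John domains. On each of them $u$ belongs to $L^\infty\cap H^1$, by \eqref{ball}, \eqref{sup} and \eqref{korn}. Hence $u\in L^\infty(\Omega)\cap H^1(\Omega\setminus K)$, and $u\in SBV^2(\Omega)$ by \cite[Proposition 4.4]{AFP}.
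\end{proof}

\end{document}
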